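# PRGs for Lipschitz and Threshold Functions of Polynomials over the Hypercube

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct pseudorandom generators (PRGs) for functions of a degree $\ell$ polynomial on $\{1,-1\}^n$. For Lipschitz functions and error $\varepsilon$ we obtain seed-length $\ell\log n\cdot(\ell/\varepsilon)^{o(1)}$. This improves the bound $(\log n)\tilde O(\ell^2/\varepsilon^2)$ of Kane and Meka, and for $\ell\le n^{0.99}$ it is optimal up to the subpolynomial factor.

We then turn to polynomial threshold functions (PTFs), the class that motivated their work, and obtain seed-length $O(\ell\log n)+\tilde O(\ell^{14}/\varepsilon^2)$. Earlier generators for Boolean PTFs with logarithmic dependence on $n$ were at least exponential in $\ell$. The proof uses the recent resolution of the Gotsman–Linial conjecture. For every fixed degree we also obtain seed-length $O(\log n)+\varepsilon^{-o(1)}$.

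## 1 Introduction

We ask how many random bits are needed to reproduce the distribution of a low-degree real polynomial on the hypercube. Throughout, $U$ is uniform on $\{1,-1\}^n$, $\|P\|=\mathbb E[P(U)^2]^{1/2}$, $\ell\ge1$ and $0<\varepsilon<1/2$.

**Definition 1.1.** *A random string $X$ $\varepsilon$-fools Lipschitz functions of degree $\ell$ if, for every 1-Lipschitz $\psi:\mathbb R\to\mathbb R$ and every $P$ of degree at most $\ell$,*
$$|\mathbb E\,\psi(P(X))-\mathbb E\,\psi(P(U))|\le\varepsilon\|P\|.$$
*It $\varepsilon$-fools degree $\ell$ PTFs if $|\mathbb P[P(X)>0]-\mathbb P[P(U)>0]|\le\varepsilon$ for every such $P$.*

Kane and Meka [KM] fooled Lipschitz functions with seed-length $O((\log n+\log^2(\ell/\varepsilon))\,\ell^2/\varepsilon^2)$, and we know of no later improvement. Our first result makes the dependence on $\ell$ nearly linear and the dependence on $1/\varepsilon$ subpolynomial.

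**Theorem 1.2.** *There is an explicit generator that $\varepsilon$-fools Lipschitz functions of degree $\ell$ with seed-length*
$$O(\ell\log n)+\ell\cdot\min(\ell,\log n)\cdot2^{O(\sqrt{\log(\ell/\varepsilon)})}.$$

The generator in [KM] was applied to uniform sparsest cut. That integrality gap is now known up to a power of $\log\log n$ [OAI2], and we do not pursue it.

### 1.1 PRGs for Polynomial Threshold Functions

Kane and Meka viewed their theorem as a step towards fooling PTFs of degree $O(\log n)$. The known seed-lengths for Boolean PTFs are $(\ell/\varepsilon)^{O(\ell)}\log n$ [MZ], $C_\ell\,\varepsilon^{-O(1)}\log n$ with $C_\ell$ growing very rapidly [Kan1], and $2^{O(\sqrt{\ell\log n})}+\mathrm{polylog}(1/\varepsilon)$ [ST]. None of these is $n^{o(1)}$ once $\ell\ge\log n$. Polynomial dependence on $\ell$ has been achieved for Gaussian inputs [OSTK, KeM, DK]. We achieve it on the hypercube.

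**Theorem 1.3.** *There is an explicit generator that $\varepsilon$-fools degree $\ell$ PTFs with seed-length*
$$O\big(\ell\log n+\ell^{14}\varepsilon^{-2}\log^7(\ell/\varepsilon)\big).$$

No assumption is made on the coefficients of the polynomial. The proof uses the average sensitivity bound of the preprint [OAI1], stated below as Theorem 3.2. Our other results do not.

For small degree we can do better in $\varepsilon$. Subpolynomial dependence on $1/\varepsilon$ together with logarithmic dependence on $n$ was known only for $\ell\le2$ [MZ, KR].

**Theorem 1.4.** *There is an explicit generator that $\varepsilon$-fools degree $\ell$ PTFs with seed-length $O(\ell\log n)+2^{O(\ell\sqrt{\log(\ell/\varepsilon)})}$.*

### 1.2 Limits on the Seed-length

The leading term in all three theorems is necessary (see the appendix for the proof).

**Proposition 1.5.** *For $\ell\le n$, a generator that $(1/7)$-fools Lipschitz functions of degree $\ell$, or degree $\ell$ PTFs, has seed-length at least $\ell\log(n/\ell)-1$.*

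In particular, the non-explicit bound $O(\log n+\ell\log(1/\varepsilon))$ mentioned in [KM] cannot hold for growing $\ell$. Theorem 1.3 is optimal up to a constant factor when $\varepsilon\le1/7$ and $\ell/\varepsilon\le(\log n)^{1/14}$.

We do not reach the ideal seed-length $O(\ell\log n+\log(1/\varepsilon))$. Even $\mathrm{poly}(\ell,\log(n/\varepsilon))$ in Theorem 1.2 would fool symmetric functions of quasipolynomially many ANDs of polylogarithmic width, and so would separate $\mathsf{NP}$ from $\mathsf{ACC}^0$ (see [ST]). We also leave open whether $\mathrm{poly}(\ell/\varepsilon)$-wise independence alone fools Boolean PTFs.

## 2 Proof Outline

### 2.1 PRGs for Lipschitz Functions of Polynomials

As in [KM], we hash the variables into buckets and delete the monomials that are hashed badly. Where [KM] makes the polynomial linear in each bucket, we allow degree $j\approx\sqrt{\log(\ell/\varepsilon)}$. Then $\ell2^j$ buckets suffice.

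Inside a bucket we first reduce the number of variables to $\mathrm{poly}(\ell/\varepsilon)$. Related reductions appear in [KR] for quadratics and in [GKR] for Gaussian polynomials. We then apply the Nisan–Wigderson generator [NW] with the Razborov–Wigderson function [RW], in the manner of [LVW, ST]. Instead of a union bound over monomials, we discard the bad ones at small $L^2$ cost.

### 2.2 PRGs for Polynomial Threshold Functions

The generator fills pseudorandom buckets with independent $k$-wise independent strings, as in [AW, MZ]. To analyze it we replace the sign of $P$ by a smooth function of $P/|Q_J|$. Here $Q_J$ lists the scaled derivatives of $P$ along a sparse random *test set* $J$. Mollifiers built from derivatives come from the Gaussian setting [OSTK, KeM], and a single vector of all derivatives is also used in [DK]. On the cube we must restrict to a test set, since derivatives in a few directions can be arbitrarily large. There are three steps.

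1. At most points, $|Q_J|$ is comparable to $|P|$. This is a restriction lemma with polynomial dependence on $\ell$; compare [KKL]. We prove it by a recursion over scales, in the spirit of [Kan2].
2. At every point, $Q_J$ very probably has small derivatives along a much sparser pseudorandom bucket, apart from a few coordinates. The counting is inspired by the deletion method [JR] and the encoding argument of [ALWZ].
3. A shallow decision tree handles those coordinates, and Taylor expansion applies at its leaves.

This gives seed-length $\mathrm{poly}(\ell/\varepsilon)\log n$. Theorems 1.3 and 1.4 follow once we extend the dimension reduction to PTFs.

## 3 Preliminaries

### 3.1 Polynomials and Limited Independence

Polynomials are multilinear, $Q=\sum_S\hat Q(S)x_S$, and may take values in a Euclidean space with norm $|\cdot|$. We write
$$\partial_SQ=\sum_{E\supseteq S}\hat Q(E)x_{E\setminus S},\qquad \|Q\|_q=(\mathbb E|Q(U)|^q)^{1/q},\qquad \mathrm{Inf}_i(Q)=\|\partial_{\{i\}}Q\|^2.$$
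We use hypercontractivity [O'D] in two forms:
$$\|Q\|_q^2\le\sum_S(q-1)^{|S|}|\hat Q(S)|^2\quad(q\ge2),\tag{3.1}$$
$$\sum_S\gamma^{|S|}\hat f(S)^2\le\|f\|_{1+\gamma}^2\quad(0\le\gamma\le1).\tag{3.2}$$
For vector-valued $Q$, (3.1) follows from the scalar case and the triangle inequality in $L^{q/2}$.

A *$p$-random set* contains each element independently with probability $p$. For $t$ a power of two, a $k$-wise independent uniform map $[n]\to[t]$ can be sampled with $O(k\log(nt))$ bits. Products of strings are coordinatewise, and logarithms are base two. We prove error bounds $O(\varepsilon)$, which suffices after rescaling. For PTFs we assume that $P$ is nowhere zero on the cube, by subtracting a tiny positive constant.

Orthogonality of monomials gives the following observation, used in [KM].

**Fact 3.1.** *Let $P'$ be obtained from a degree $\ell$ polynomial $P$ by deleting a random set of monomials, each with probability at most $\beta$. Let $\sigma$ be $2\ell$-wise independent, and independent of the pair formed by this set and a random string $x$. Then $\mathbb E|P(\sigma x)-P'(\sigma x)|\le\sqrt\beta\,\|P\|$.*

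### 3.2 Results We Use

**Theorem 3.2** ([OAI1]). *A degree $\ell$ PTF on $m$ variables has average sensitivity at most $8\ell\sqrt m$.*

The next lemma is a standard consequence, proved in the appendix.

**Lemma 3.3.** *Let $Q$ be a nowhere-zero vector-valued polynomial of degree at most $\ell$. Let $x$ be uniform, and obtain $x'$ by resampling a $\rho$-random set of coordinates. Then $\mathbb E\,\angle(Q(x),Q(x'))\le8\pi\ell\sqrt\rho$.*

**Theorem 3.4** ([BNS]). *Let $\mathrm{GIP}(y)=(-1)^{\sum_{a\le m}\prod_{c\le v}y_{a,c}}$ for uniform bits $y_{a,c}\in\{0,1\}$. Suppose that for each $c\le v$ the event $\mathcal C_c$ does not depend on $(y_{a,c})_{a\le m}$. Then $|\mathbb E[\mathrm{GIP}\cdot1_{\mathcal C_1\cap\dots\cap\mathcal C_v}]|\le\exp(-m/4^v)$.*

**Theorem 3.5** ([MOO, CW]). *If a real polynomial $Q$ of degree at most $\ell$ has variance 1 and all influences at most $\tau$, then $\mathbb P[|Q(U)|\le\alpha]=O(\ell\alpha^{1/\ell}+\ell\tau^{1/(8\ell)})$ for all $\alpha>0$.*

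**Theorem 3.6** ([ST]). *Size $S$ circuits consisting of an arbitrary linear threshold gate over AND gates are $\varepsilon$-fooled by an explicit generator with seed-length $2^{O(\sqrt{\log S})}+\mathrm{polylog}(1/\varepsilon)$.*

## 4 PRGs for Lipschitz Functions of Polynomials

In this section $\|P\|=1$ and $\psi$ is 1-Lipschitz.

### 4.1 Dimension Reduction

**Lemma 4.1.** *For $0<\delta<1/2$ there is an $N$ with $\delta^{-2}\le N\le2^{O(\ell)}\delta^{-12}$ and the following property. Using $O(\ell\log(nN))$ bits, one can sample a $4\ell$-wise independent $\sigma\in\{1,-1\}^n$ and, independently, a pairwise independent $h:[n]\to[N]$, such that for uniform $z\in\{1,-1\}^N$ the string $X_i=\sigma_iz_{h(i)}$ $O(\delta)$-fools Lipschitz functions of degree $\ell$.*

*Proof.* Take the least powers of two $t\ge\ell^2/\delta^2$ and $m\ge9^\ell t^2/\delta^6$, and put $N=tm$. Let $h=(g,h')$, where $g:[n]\to[t]$ is pairwise independent and $h':[n]\to[m]$ is $4\ell$-wise independent, chosen independently of $g$. The fibers of $g$ are called blocks.

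Delete the monomials having two variables in one block, obtaining $P_g$. By Fact 3.1 this costs $O(\delta)$ under both $X$ and $U$. At a further cost $O(\delta)$, convolve $\psi$ with a bump of width $\delta$, so that $|\psi''|,|\psi'''|=O(\delta^{-2})$.

**Claim 4.2.** *For $c_0\in\mathbb R$ and $s\in[0,\infty)^m$, let $\Psi(s)=\mathbb E_z\,\psi(c_0+\sum_az_a\sqrt{s_a})$. Then*
$$|\Psi(s)-\Psi(s')|\le O(\delta^{-2})\Big(\Big|\sum_a(s_a-s'_a)\Big|+|s-s'|\Big(\sum_a(s_a+s'_a)\Big)^{1/2}\Big).$$

*Proof.* For $s_a>0$, the derivative $\partial\Psi/\partial s_a$ is half the average of $\psi''(c_0+\sum_{b\ne a}z_b\sqrt{s_b}+\xi)$, with $\xi$ uniform on $[-\sqrt{s_a},\sqrt{s_a}]$. It is therefore within $\|\psi'''\|_\infty\sqrt{s_a}$ of $\frac12\mathbb E\,\psi''(c_0+\sum_bz_b\sqrt{s_b})$, which does not depend on $a$. Integrate from $s$ to $s'$ and apply Cauchy–Schwarz. $\square$

Fix $g$, and pass from $U$ to $X$ one block at a time. In the current block $P_g=c_0+\sum_ic_ix_i$, where the coefficients depend on the other blocks. Put $c=(c_i)_{i\ne0}$. Multiplying the uniform bits of this block by the signs $z_{h(i)}$ does not change their distribution. So, after averaging over this block's $m$ signs, the two hybrids give $\Psi(s)$ and $\Psi(s')$, where
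$$s_a=\Big(\sum_{i:h'(i)=a}c_i\sigma_i\Big)^2,\qquad s'_a=\Big(\sum_{i:h'(i)=a}c_iU_i\Big)^2$$
and $i$ ranges over the block.

Each $c_i$ has degree at most $\ell-1$. Hence a product of two of these quantities is a sum of terms that each involve at most $4\ell$ pairs $(\sigma_i,h'(i))$. We may therefore compute first and second moments as though $\sigma$ and $h'$ were fully independent. In that case $c$ is independent of the current block, and it is the value at a uniform point of a vector-valued polynomial of norm at most 1. By (3.1), $\mathbb E|c|^4\le9^\ell$. Since
$$s_a-s_a'=2\sum_{\substack{i<i'\\h'(i)=h'(i')=a}}c_ic_{i'}(\sigma_i\sigma_{i'}-U_iU_{i'}),$$
we get
$$\mathbb E\Big(\sum_a(s_a-s_a')\Big)^2=\mathbb E|s-s'|^2\le\frac{4\cdot9^\ell}m,\qquad\mathbb E\sum_a(s_a+s'_a)\le2.$$
By Claim 4.2 each block costs $O(3^\ell\delta^{-2}m^{-1/2})=O(\delta/t)$. $\square$

For fixed $\sigma$ and $h$, the value $P(X)$ is a polynomial of degree at most $\ell$ in $z$, and its squared norm has mean 1. Drawing $z$ from a generator with error $\delta'$ thus adds at most $\delta'$ to the error. We always skip the reduction if $N\ge n$, so it costs $O(\ell\log n)$ bits.

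### 4.2 A Generator for Few Variables

**Lemma 4.3.** *Let $N\ge2$, $0<\delta<1/2$ and $u=\lceil\sqrt{\log(N/\delta)}\rceil$. Lipschitz functions of degree $\ell$ in $N$ variables are $O(\delta)$-fooled by an explicit generator with seed-length $\ell^42^{O(u)}$.*

*Proof.* Put $v=2u$, $s=\lceil\log N\rceil$ and $b=\ell s2^u$. We choose $m$ below. Let $f$ be the function on $r=mvb$ bits obtained from GIP by replacing each input $y_{a,c}$ with the parity of a group of $b$ bits. We say that player $c$ owns this group.

Choose sets $S_1,\dots,S_N$ of size $r$ in a universe of size $O(r^2)$, with pairwise intersections at most $s$. Graphs of polynomials of degree less than $s$ over a field of size $\Theta(r)$ will do [NW]. The generator outputs $\sigma_if(y|_{S_i})$ for $i\le N$, where $y$ is uniform and $\sigma$ is $2\ell$-wise independent.

Replace uniform bits by the values $f(y|_{S_i})$ one at a time, keeping the mask $\sigma$. The $i$th step changes the expectation by
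$$\tfrac12\sum_{\beta=\pm1}\beta\,\mathbb E\big[f(y|_{S_i})\,\psi(P^\beta)\big],$$
where $P^\beta$ is the value of $P$ on the hybrid whose $i$th unmasked bit is $\beta$. We show that each expectation is $O(\delta/N)$.

Fix $\beta$, the uniform bits, and $y$ outside $S_i$. Apart from its mask, each monomial of $P$ is now a function of a fixed set of at most $\ell s$ bits of $y|_{S_i}$. Choose one *live* bit at random in each group. Delete a monomial if its set contains a live bit of every player. For one player this has probability at most $\ell s/b=2^{-u}$, and the players are independent. By Fact 3.1, deletion costs at most $2^{-uv/2}\le\delta/N$.

Now fix $\sigma$, the live positions, and all non-live bits. Then $f$ is GIP on the live bits, up to negating inputs. The remaining polynomial is a sum $\sum_cP_c$ in which $P_c$ does not depend on the bits of player $c$, and $\sum_c|P_c|\le M:=(N+1)^\ell$.

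Round each $P_c$ to a multiple of $\delta/(Nv)$. This costs $\delta/N$ and leaves $K=O(MNv/\delta)$ possible values for each $c$. We may assume $\psi(0)=0$. Theorem 3.4 then bounds the remaining expectation by $(M+1)K^v\exp(-m/4^v)$. This is at most $\delta/N$ for some $m=\ell2^{O(u)}$. Hence $r=\ell^22^{O(u)}$, and the seed-length is $O(r^2+\ell\log N)$. $\square$

*Proof of Theorem 1.2.* Let $j=\lceil\sqrt{\log(\ell/\varepsilon^2)}\rceil$, and let $t$ be the least power of two with $t\ge\ell2^j$. Apply Lemmas 4.1 and 4.3 with degree $j$ and $\delta=\varepsilon/t$. Here $\log(N/\delta)=O(j^2)$. We obtain a generator $G_0$ that $O(\varepsilon/t)$-fools Lipschitz functions of degree $j$ with seed-length $2^{O(j)}\log n$.

Hash the variables into $t$ buckets with a $(j+1)$-wise independent map. Fill the buckets from independent copies of $G_0$, and multiply the result by a $2\ell$-wise independent mask.

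A monomial has more than $j$ variables in some bucket with probability at most
$$\binom{\ell}{j+1}t^{-j}\le\ell2^{-j^2}\le\varepsilon^2.$$
By Fact 3.1, deleting these monomials costs $O(\varepsilon)$. Now replace the buckets one at a time. Given the hash, the mask and the other buckets, we have a polynomial of degree at most $j$ in the current bucket. Because of the mask, its squared norm has mean at most 1. Each step therefore costs $O(\varepsilon/t)$.

This gives error $O(\varepsilon)$ with seed-length $\ell\,2^{O(j)}\log n$. Finally, precede this generator by Lemma 4.1 with degree $\ell$ and $\delta=\varepsilon$. At a cost of $O(\ell\log n)$ bits, this replaces $\log n$ by $\min(\log n,\,O(\ell+\log(1/\varepsilon)))$. The theorem follows. $\square$

## 5 PRGs for Polynomial Threshold Functions

**Theorem 5.1.** *Degree $\ell$ PTFs are $\varepsilon$-fooled by an explicit generator with seed-length $O(\ell^{13}\varepsilon^{-2}\log^6(\ell/\varepsilon)\log n)$.*

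We set
$$q=20\lceil\log(\ell/\varepsilon)\rceil,\quad B=10^5\ell q^3,\quad R=1000B,\quad k=3\ell^3q^2,\quad\Lambda=\frac{\varepsilon^2}{R\ell^8}.$$
Let $\lambda$ be the largest power of $1/2$ that is at most $\Lambda/(8\ell)$, and let $T=\lceil\lambda^{-1}\ln(1/(\varepsilon\lambda))\rceil$.

The generator independently samples sets $I_1,\dots,I_T\subseteq[n]$ and strings $Y_1,\dots,Y_{T+1}$. Each $I_t$ has $k$-wise independent membership indicators of mean $\lambda$, and each $Y_t$ is $k$-wise independent. The output $X$ equals $Y_t$ on the bucket $V_t=I_t\setminus\bigcup_{s<t}I_s$. It equals $Y_{T+1}$ on the leftover set $L=[n]\setminus\bigcup_tI_t$.

We may assume $1/\lambda\le n$, since otherwise $n$ random bits meet the claimed bound. The seed-length is then $O(Tk\log n)$, where $T=O(\ell^{10}q^4/\varepsilon^2)$, as required.

For the analysis, define for $J\subseteq[n]$ the vector-valued polynomial
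$$Q_J=\big(R^{|E|/2}\,\partial_EP\big)_{E\subseteq J}.$$
Its coordinate $E=\emptyset$ is $P$, so it is nowhere zero. At a given point $x$, put
$$w_E=R^{|E|}(\partial_EP(x))^2,\qquad W(J;S)=\sum_{S\subseteq E\subseteq J\cup S}w_E,\qquad W(J)=W(J;\emptyset).$$
Since $\partial_S\partial_EP$ equals $\partial_{S\cup E}P$ for disjoint sets and vanishes otherwise,
$$R^{|S|}|\partial_SQ_J(x)|^2=W(J;S).\tag{5.1}$$

### 5.1 Random Restrictions of Polynomials

For a nonzero real polynomial $Q$, let $\mu(Q)=\sum_S|S|\hat Q(S)^2/\|Q\|^2$. Let $P_{K,x}$ be $P$ with the variables outside $K$ fixed according to $x$.

**Lemma 5.2.** *For $p$-random $K$ and uniform $x$, the quantity $a(p)=\mathbb E\,\mu(P_{K,x})$ satisfies $a(p)=O(\ell^{7/2}\sqrt p)$.*

*Proof.* Let $\gamma=1/(2\ell)$. Fix a nowhere-zero $Q$ of degree at most $\ell$ on the variables $K$, with $\|Q\|=1$. Let $I$ be a $\gamma$-random subset of $K$. Let $u,u'$ be the restrictions of $Q$ by two independent uniform assignments to $I$, viewed as vectors in $L^2(\{1,-1\}^{K\setminus I})$.

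For every $I$ we have $\mathbb E\|u'\|^2=1$. Also $\mathbb E[\|u'\|^2\mu(u')]=(1-\gamma)\mu(Q)$. Therefore
$$\mathbb E\,\mu(u)-(1-\gamma)\mu(Q)=\mathbb E\big[\|u'\|^2(\mu(u)-\mu(u'))\big]\le\ell\,\mathbb E\big[\|u'\|^2\sin\angle(u,u')\big].$$
The inequality holds because $\mu$ is the Rayleigh quotient of an operator with spectrum in $[0,\ell]$, and the difference of the projections onto $u$ and $u'$ has eigenvalues $\pm\sin\angle(u,u')$ and $0$.

By (3.2) and (3.1),
$$\mathbb E\|u'\|^4=\sum_S\gamma^{|S|}\widehat{Q^2}(S)^2\le\|Q\|_{2+2\gamma}^4\le\Big(\sum_S(1+2\gamma)^{|S|}\hat Q(S)^2\Big)^2\le(1+4\gamma\mu(Q))^2.$$
Hence $\mathbb E(\|u'\|^2-1)^2\le16\gamma\mu(Q)$. For $\xi>256\ell$ we have $\xi\le(\xi-1)^2/(64\ell)$. Splitting according to whether $\|u'\|^2>256\ell$ now gives
$$\mathbb E\,\mu(u)\le(1-3\gamma/4)\,\mu(Q)+256\,\ell^2\,\mathbb E\,\angle(u,u').$$

Apply this to the normalization of $P_{K,x}$, with $p\le1/2$, and average. The set $J=K\setminus I$ is $(1-\gamma)p$-random. Given $J$, the set $I$ is a $\rho$-random subset of $[n]\setminus J$ with $\rho\le2p\gamma$. Lemma 3.3, applied to the vector-valued polynomial $x\mapsto P_{J,x}$, yields
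$$a((1-\gamma)p)\le(1-3\gamma/4)\,a(p)+C\ell^3\sqrt{p\gamma}$$
for an absolute constant $C\ge1$.

Let $A=8C\ell^3/\sqrt\gamma$. For $p\ge1/4$ we have $a(p)\le\ell\le A\sqrt p$. Since $1-5\gamma/8\le\sqrt{1-\gamma}$, the recursion carries the bound $a(p)\le A\sqrt p$ from $p$ to $(1-\gamma)p$. The bound therefore holds for all $p>0$. $\square$

**Corollary 5.3.** *For $\Lambda$-random $J_0$ and uniform $x$, we have $W(J_0)\le2P(x)^2$ with probability $1-O(\varepsilon)$.*

*Proof.* Sample $J_0$ as a $1/(R\ell)$-random subset of a $p$-random set $K$, where $p=\varepsilon^2/\ell^7$. Condition on $K$ and on $x$ outside $K$. Rescale so that $Q=P_{K,x}$ has norm 1. Then
$$\mathbb E[W(J_0)-P(x)^2]=\sum_E\hat Q(E)^2\big((1+1/\ell)^{|E|}-1\big)\le2\mu(Q).$$
So the nonnegative quantity $W(J_0)-P(x)^2$ exceeds $1/4$ with probability at most $8\mu(Q)$. As $\mathrm{Var}(Q)\le\mu(Q)$, Chebyshev's inequality gives $\mathbb P[P(x)^2<1/4]=O(\mu(Q))$. Average and apply Lemma 5.2. $\square$

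### 5.2 Removing a Few Coordinates from a Bucket

The next lemma holds at every point $x$. It uses only that $w_E\ge0$, that $w_\emptyset>0$, and that $w_E=0$ for $|E|>\ell$.

**Lemma 5.4.** *Fix $A\subseteq[n]$ and an integer $m\ge1$. Let $J_0$ be $\Lambda$-random. Let $I$ be independent of $J_0$, with $\mathbb P[S\subseteq I]\le\theta^{|S|}$ whenever $|S|\le\ell m$. Put $J=J_0\cup(A\setminus I)$. Except with probability $(4\ell\theta/\Lambda)^m$, there is a set $C\subseteq I$ with $|C|\le\ell(m-1)$ and*
$$\sum_{\emptyset\ne S\subseteq I\setminus C}W(J;S)\le W(J).$$

*Proof.* Let $\gamma=\theta/\Lambda$. We may assume $\gamma\ell\le1$. For $S\subseteq K$ put $\pi(K;S)=W(K;S)/W(K)$. Then
$$\sum_{\emptyset\ne S\subseteq K}\gamma^{|S|}\pi(K;S)=\sum_{E\subseteq K}\frac{w_E}{W(K)}\big((1+\gamma)^{|E|}-1\big)\le2\gamma\ell.\tag{5.2}$$

Below, $(S_1,\dots,S_m)$ ranges over tuples of disjoint nonempty sets of size at most $\ell$. We write $S_{<r}$ and $S_{\ge r}$ for the corresponding unions, and $\Sigma$ for the whole union.

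Suppose that no suitable $C$ exists, and let $Z_r=\sum_{S\subseteq I\setminus S_{<r}}W(J;S)$. Since $C=S_{<r}$ fails, the nonempty sets contribute at least half of $Z_r$. Summing over $S_m,\dots,S_1$ in turn gives
$$\sum_{\Sigma\subseteq I}\ \prod_{r=1}^m\frac{W(J;S_r)}{Z_r}\ge2^{-m}.$$
Define $K_r=J_0\cup(A\setminus S_{<r})\cup S_{\ge r}$, which makes no reference to $I$. When $\Sigma\subseteq I$,
$$J\cup S_r\subseteq K_r\subseteq J\cup(I\setminus S_{<r}).$$
The first inclusion gives $W(J;S_r)\le W(K_r;S_r)$. The second gives $Z_r\ge W(K_r)$, because each $E\subseteq K_r$ is counted in the term $S=E\setminus J$ of $Z_r$. So the failure probability is at most
$$2^m\sum_{S_1,\dots,S_m}\theta^{|\Sigma|}\ \mathbb E_{J_0}\prod_r\pi(K_r;S_r).\tag{5.3}$$

Let $K$ and $J_1$ be independent $\Lambda$-random sets. The event $\Sigma\subseteq K$ has probability $\Lambda^{|\Sigma|}$. Conditioned on it, $(K\setminus\Sigma)\cup(J_1\cap\Sigma)$ is distributed as $J_0$. Substituting this set for $J_0$ turns $K_r$ into
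$$K'_r=(K\cup A)\setminus(S_{<r}\setminus J_1).$$
Thus (5.3) equals
$$2^m\,\mathbb E_{K,J_1}\sum_{\Sigma\subseteq K}\ \prod_r\gamma^{|S_r|}\pi(K'_r;S_r).$$
The set $K'_r$ contains $S_r$ and does not depend on $S_r,\dots,S_m$. Applying (5.2) for $r=m,\dots,1$ bounds this expression by $(4\gamma\ell)^m$. $\square$

### 5.3 Fooling One Bucket

Let $Q$ be a vector-valued polynomial on $\{1,-1\}^V$. Call $y$ *certified* for $Q$ if some $C\subseteq V$ with $|C|\le\ell q$ satisfies
$$\sum_{\emptyset\ne S\subseteq V\setminus C}R^{|S|}|\partial_SQ(y)|^2\le16\,|Q(y)|^2.\tag{5.4}$$
Let $\Phi(s)=1/(1+e^{-8q(s-3/8)})$. Then $\Phi(s)\le e^{-q}$ for $s\le1/4$, and $\Phi(s)\ge1-e^{-q}$ for $s\ge1/2$. On the complex strip $|\mathrm{Im}\,s|\le1/(8q)$, the function $\Phi$ is analytic and $|\Phi|\le1$.

**Lemma 5.5.** *Let $Q$ be nowhere zero and of degree at most $\ell$. Let $e$ be a unit vector, and put $F=\Phi(\langle e,Q\rangle/|Q|)$. For $k$-wise independent $Y$ and uniform $y$,*
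$$|\mathbb E F(Y)-\mathbb EF(y)|\le\mathbb P[y\text{ is not certified}]+O(\ell q2^{-q}).$$

*Proof.* For a restriction $Q'$ of $Q$, write $a_i^2=\sum_{|S|=i}|\hat Q'(S)|^2$. Call $Q'$ *flat* if $B^ia_i^2\le a_0^2$ for all $i$.

**Claim 5.6.** *There is a decision tree of depth at most $2\ell^3q^2$ such that a uniform $y$ is certified and reaches a non-flat leaf with probability $O(\ell q2^{-q})$.*

*Proof.* Let $c=\ell q$. At a node whose polynomial $Q'$ is not flat, choose $j\ge1$ maximizing $B^ja_j^2$. Call a free variable $i$ *heavy* if
$$\sum_{|S|=j,\ S\ni i}|\hat Q'(S)|^2\ge\frac{a_j^2}{2c}.$$
There are at most $2c\ell$ heavy variables. One round queries all of them. Stop at a flat polynomial or after $c$ rounds.

At a non-flat node, let $H(y)=(\partial_SQ'(y)-\hat Q'(S))_{|S|=j}$. By (3.1) and the choice of $j$,
$$\|Q'\|_q^2\le\sum_iq^ia_i^2\le2B^ja_j^2,$$
$$\|H\|_q^2\le\sum_{i\ge1}q^i\binom{j+i}{i}a_{j+i}^2\le a_j^2\sum_{i\ge1}(q\ell/B)^i\le a_j^2/64.$$
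Given that $y$ reaches the node, Markov's inequality shows that, except with probability $2\cdot2^{-q}$,
$$|Q(y)|^2\le8B^ja_j^2\quad\text{and}\quad|H(y)|\le a_j/4.\tag{5.5}$$

Suppose that (5.5) holds and that $C$ certifies $y$. We show that $C$ contains a heavy variable. If it does not, the $j$-sets of free variables that avoid $C$ carry coefficient weight at least $a_j^2/2$. The left side of (5.4) is then at least
$$R^j(2^{-1/2}-1/4)^2a_j^2\ge200B^ja_j^2>16|Q(y)|^2,$$
a contradiction.

A path to a non-flat leaf visits $c+1$ non-flat nodes, and their heavy sets are disjoint. As $|C|\le c$, the event (5.5) must fail at one of them. A union bound over the rounds proves the claim. $\square$

**Claim 5.7.** *On a flat leaf, $\ell q$-wise independence fools $F$ with error $6\cdot2^{-q}$.*

*Proof.* Rescale so that the polynomial at the leaf is $Q_0+Z(y)$, with $|Q_0|=1$ and $\mathbb EZ=0$. By flatness and (3.1), $\|Z\|_q^2\le2q/B$. For a fixed value of $Z$, consider
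$$g(\zeta)=\Phi\left(\frac{\langle e,Q_0\rangle+\zeta\langle e,Z\rangle}{\sqrt{1+2\zeta\langle Q_0,Z\rangle+\zeta^2|Z|^2}}\right),\qquad g(1)=F.$$
The expression under the root factors as $(1+\zeta\alpha)(1+\zeta\bar\alpha)$ with $|\alpha|=|Z|$. Put $\rho=1/(24q)$. For complex $\zeta$ with $|\zeta||Z|\le\rho$, the input to $\Phi$ is within $\frac{1+\rho}{1-\rho}-1\le3\rho$ of the real number $\langle e,Q_0\rangle$. So $g$ is analytic and bounded by 1 on this disc.

The $i$th Taylor coefficient $g_i(Z)$ is a homogeneous polynomial of degree $i$ in $Z$. Cauchy's estimate gives $|g_i(Z)|\le(\tau/2)^i$, where $\tau=48q|Z|$. It follows that, for every $y$,
$$\Big|F-\sum_{i<q}g_i(Z)\Big|\le3\tau^q.$$
Indeed, for $\tau\le1$ we sum the tail of the series, and for $\tau>1$ we bound $F$ and the first $q$ terms separately.

Since $q$ is even, both $\tau^q$ and $\sum_{i<q}g_i(Z)$ are polynomials in $y$ of degree at most $\ell q$. Their expectations are unchanged under $\ell q$-wise independence. Finally, $\mathbb E\tau^q\le(48q\sqrt{2q/B})^q\le2^{-q}$. $\square$

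As $k\ge2\ell^3q^2+\ell q$, the strings $Y$ and $y$ reach each leaf with the same probability, and $Y$ remains $\ell q$-wise independent there. Apply Claim 5.7 on the flat leaves. On the other leaves use $0\le F\le1$ and Claim 5.6. $\square$

### 5.4 The Hybrid Argument

*Proof of Theorem 5.1.* Let $J_0$ be $\Lambda$-random and independent of everything else. It is used only in the analysis. Put
$$J=J_0\cup L,\qquad s(x)=P(x)/|Q_J(x)|.$$
Let $X^t$ agree with $X$ on $V_1\cup\dots\cup V_t$ and with an independent uniform $U$ elsewhere.

*The uniform end.* For $|S|\le k$ we have $\mathbb P[S\subseteq L]=(1-\lambda)^{T|S|}\le(\varepsilon\lambda)^{|S|}$. Apply Lemma 5.4 at $x=U$, with $A=\emptyset$, $I=L$ and $m=1$. Except with probability $\varepsilon$,
$$W(J)\le\sum_{S\subseteq L}W(J_0;S)\le2W(J_0).$$
By Corollary 5.3, $|s(U)|\ge1/2$ with probability $1-O(\varepsilon)$. So for either sign,
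$$\mathbb E\,\Phi(\pm s(X^0))\ge\mathbb P[\pm P(U)>0]-O(\varepsilon).$$

*One step.* Let $1\le t\le T$. Condition on $J_0$, on all the sets $I_1,\dots,I_T$, and on $X^{t-1}$ outside $V_t$. Then $X^{t-1}$ is uniform on $V_t$, and $X^t$ equals $Y_t$ there. Apply Lemma 5.5 to $Q_J$ as a polynomial in the variables of $V_t$. The step costs $O(\ell q2^{-q})$ plus the probability that $X^{t-1}$ is not certified on $V_t$.

To bound that probability, condition instead on $X^{t-1}$ and on the sets $I_r$ with $r\ne t$. The string $X^{t-1}$ is determined by $U$ and the first $t-1$ sets and strings, so $I_t$ and $J_0$ keep their joint distribution. With $A=[n]\setminus\bigcup_{r\ne t}I_r$ we have $J=J_0\cup(A\setminus I_t)$. Apply Lemma 5.4 with $I=I_t$ and $m=q$. By (5.1) and $V_t\subseteq I_t$, the string $X^{t-1}$ is certified except with probability $(4\ell\lambda/\Lambda)^q\le2^{-q}$.

The $T$ steps together cost $O(T\ell q2^{-q})=O(\varepsilon)$. Using $\Phi(s)\le1_{s>1/4}+e^{-q}$, we conclude that
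$$\mathbb P[\pm s(X^T)>1/4]\ge\mathbb P[\pm P(U)>0]-O(\varepsilon).\tag{5.6}$$

*The leftover set.* The two inequalities (5.6) show that $X^T$ fools the sign of $P$ with error $O(\varepsilon)$. Their sum shows that $|s(X^T)|>1/4$ with probability $1-O(\varepsilon)$. On that event $W(L)\le W(J)\le16P(X^T)^2$. This says that $X^T$ is certified for the scalar polynomial $P$ on $L$, with $C=\emptyset$.

Apply Lemma 5.5 once more, with $Q=P$ and $e=1$. Now $F$ is within $e^{-q}$ of $1_{P>0}$. Passing from $X^T$ to $X$ therefore costs $O(\varepsilon)$. $\square$

## 6 Dimension Reduction for Polynomial Threshold Functions

We use a variant of the regularity lemma of [DSTW], proved in the appendix.

**Lemma 6.1.** *There are $\Delta,\ 1/\eta\le(\ell/\varepsilon)^{O(\ell)}$, with $\eta\le1\le\Delta$, for which the following holds. Every nowhere-zero $P$ of degree at most $\ell$ has a decision tree of depth at most $\Delta$ such that, with probability at least $1-\varepsilon$, a uniform input reaches a leaf whose polynomial $Q$ satisfies $\mathbb P[|Q(U)|\le\eta\|Q\|]\le\varepsilon$.*

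**Lemma 6.2.** *With $\delta=\varepsilon\eta/(\ell\Delta)$, the string $X$ of Lemma 4.1 $O(\varepsilon)$-fools degree $\ell$ PTFs. Here $N\le(\ell/\varepsilon)^{O(\ell)}$.*

*Proof.* Fix a leaf with the property in Lemma 6.1. Say it assigns values $\alpha_i$ to the variables $i\in H$, and rescale its polynomial so that $\|Q\|=1$. Let $\psi(\xi)=\min(1,\max(0,\xi/\eta))$. By Lemma 4.1,
$$\mathbb E\,\psi(Q(X))\ge\mathbb P[Q(U)>0]-O(\varepsilon).$$

The map $h$ is injective on $H$ except with probability $\Delta^2/N\le\varepsilon$. When it is, define $X^*$ by overwriting $z_{h(i)}$ with $\sigma_i\alpha_i$ for each $i\in H$. Otherwise let $X^*=X$. Given $\sigma$ and such an injective $h$, the string $X$ reaches the leaf with probability $2^{-|H|}$, and it is then distributed as $X^*$. Hence
$$\mathbb P[X\text{ reaches the leaf and }P(X)>0]\ge2^{-|H|}\big(\mathbb E\,\psi(Q(X^*))-\varepsilon\big).$$

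For fixed $h$ and $z$, we can write
$$Q(X^*)-Q(X)=\sum_E\hat Q(E)\,\sigma_E\,\xi_E.$$
Here each $E$ is disjoint from $H$. The factor $\xi_E\in\{0,\pm2\}$ depends on at most $\ell$ signs $\sigma_i$, all with $i\in H$, and it vanishes unless $h(E)$ meets $h(H)$. By $4\ell$-wise independence the terms are orthogonal. Averaging over $h$ gives
$$\mathbb E(Q(X^*)-Q(X))^2\le4\ell\Delta/N\le4\varepsilon^2\eta^2.$$
So replacing $X^*$ by $X$ changes $\mathbb E\,\psi(Q)$ by at most $2\varepsilon$.

Summing over these leaves yields $\mathbb P[P(X)>0]\ge\mathbb P[P(U)>0]-O(\varepsilon)$. The same bound for $-P$ completes the proof. $\square$

*Proof of Theorem 1.3.* Apply Lemma 6.2, skipping it if $N\ge n$. This uses $O(\ell\log n)$ bits. For fixed $\sigma$ and $h$, what remains is a degree $\ell$ PTF in at most $N$ variables, with $\log N=O(\ell\log(\ell/\varepsilon))$. Fool it using Theorem 5.1. $\square$

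*Proof of Theorem 1.4.* After the same reduction, the PTF is a threshold of at most $(N+1)^\ell$ ANDs. Apply Theorem 3.6 with $\log S=O(\ell^2\log(\ell/\varepsilon))$. $\square$

## References

- [ALWZ] R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Ann. of Math.*, 2021.
- [AW] M. Ajtai, A. Wigderson. Deterministic simulation of probabilistic constant depth circuits. FOCS 1985.
- [BNS] L. Babai, N. Nisan, M. Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. *JCSS*, 1992.
- [CW] A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.*, 2001.
- [DK] I. Diakonikolas, D. Kane. Near-optimal independence for fooling Gaussian PTFs. arXiv:2612.47788.
- [DSTW] I. Diakonikolas, R. Servedio, L.-Y. Tan, A. Wan. A regularity lemma, and low-weight approximators, for low-degree polynomial threshold functions. CCC 2010.
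- [GKR] B. Ghazi, P. Kamath, P. Raghavendra. Dimension reduction for polynomials over Gaussian space and applications. CCC 2018.
- [JR] S. Janson, A. Ruciński. The deletion method for upper tail estimates. *Combinatorica*, 2004.
- [Kan1] D. Kane. A structure theorem for poorly anticoncentrated polynomials of Gaussians and applications to the study of polynomial threshold functions. *Ann. Probab.*, 2017.
- [Kan2] D. Kane. The correct exponent for the Gotsman–Linial conjecture. CCC 2013.
- [KeM] Z. Kelley, R. Meka. Random restrictions and PRGs for PTFs in Gaussian space. CCC 2022.
- [KKL] V. Kabanets, D. Kane, Z. Lu. A polynomial restriction lemma with applications. STOC 2017.
- [KM] D. Kane, R. Meka. A PRG for Lipschitz functions of polynomials with applications to sparsest cut. arXiv:1211.1109.
- [KR] D. Kane, S. Rao. A PRG for Boolean PTF of degree 2 with seed length subpolynomial in $\epsilon$ and logarithmic in $n$. CCC 2018.
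- [LVW] M. Luby, B. Veličković, A. Wigderson. Deterministic approximate counting of depth-2 circuits. ISTCS 1993.
- [MOO] E. Mossel, R. O'Donnell, K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. *Ann. of Math.*, 2010.
- [MZ] R. Meka, D. Zuckerman. Pseudorandom generators for polynomial threshold functions. arXiv:0910.4122.
- [NW] N. Nisan, A. Wigderson. Hardness vs randomness. *JCSS*, 1994.
- [OAI1] OpenAI. Average sensitivity of polynomial threshold functions. Preprint, github.com/openai/math, 2026.
- [OAI2] OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, github.com/openai/math, 2026.
- [O'D] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [OSTK] R. O'Donnell, R. Servedio, L.-Y. Tan, with an appendix by D. Kane. Fooling Gaussian PTFs via local hyperconcentration. arXiv:2103.07809.
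- [RW] A. Razborov, A. Wigderson. $n^{\Omega(\log n)}$ lower bounds on the size of depth-3 threshold circuits with AND gates at the bottom. *IPL*, 1993.
- [ST] R. Servedio, L.-Y. Tan. Luby–Veličković–Wigderson revisited. arXiv:1803.04553.

## A Missing Proofs

*Proof of Proposition 1.5.* The polynomials of degree at most $\ell$ form a space of dimension $M\ge(n/\ell)^\ell$. Suppose that the generator has at most $M/2$ outputs. The polynomials vanishing on all of them form a subspace of dimension $m\ge M/2$.

Take an orthonormal basis $Q_1,\dots,Q_m$ of this subspace, and put $K(x)=\sum_iQ_i(x)^2$. Then $K\le M$ and $\mathbb EK=m$, so $\mathbb E\sqrt K\ge m/\sqrt M$. For a standard Gaussian combination $P$ of the $Q_i$, the mean of $\|P\|_1$ is at least $\sqrt{2/\pi}\,m/\sqrt M$, while the mean of $\|P\|$ is at most $\sqrt m$.

Hence some $P$ in the subspace has $\|P\|=1$ and $\|P\|_1\ge1/\sqrt\pi$. Thus $|P|$ is not fooled. By Cauchy–Schwarz, $\mathbb P[P(U)\ne0]\ge1/\pi$. So one of $\pm P$ is positive with probability more than $1/7$, and that PTF is not fooled. $\square$

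*Proof of Lemma 3.3.* We use Peres's reduction (see [O'D]). Let $f$ be a degree $\ell$ PTF, and let $m=\lfloor2/\rho\rfloor\ge\max(2,1/\rho)$. Choose $h:[n]\to[m]$ and $x$ uniformly. Then $z\mapsto f((x_iz_{h(i)})_i)$ is a PTF of degree at most $\ell$. By Theorem 3.2, flipping one random coordinate of a uniform $z$ changes it with probability at most $8\ell/\sqrt m$.

This operation flips each input of $f$ independently with probability $1/m\in[\rho/2,1/2]$. Noise sensitivity is increasing on $[0,1/2]$, so $\mathbb P[f(x)\ne f(x')]\le8\ell\sqrt\rho$. Apply this to $f=\mathrm{sign}\langle g,Q\rangle$ for a standard Gaussian vector $g$. For fixed $x$ and $x'$, the two signs differ with probability $\angle(Q(x),Q(x'))/\pi$. $\square$

*Proof of Lemma 6.1.* Let $\tau=\eta=(\varepsilon/\ell)^{C\ell}$ for a large constant $C$. Call $Q$ *regular* if all its influences are at most $\tau\|Q\|^2$.

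A regular $Q$ has the required property. If $\mathrm{Var}(Q)\le\varepsilon\|Q\|^2/16$, this follows from Chebyshev's inequality. Otherwise apply Theorem 3.5 to $Q/\sqrt{\mathrm{Var}(Q)}$, whose influences are at most $16\tau/\varepsilon$, with $\alpha=4\eta/\sqrt\varepsilon$.

At a node whose polynomial $Q$ is not regular, rescale so that $\|Q\|=1$. Query all variables of influence at least $\tau'=\tau^2/(32\cdot81^\ell\ell)$. There are at most $\ell/\tau'$ of them. Let $Q_y$ be the resulting restriction. By (3.1),
$$\mathbb E_y\|Q_y\|^4\le9^\ell,\qquad\mathbb E_y\sum_i\mathrm{Inf}_i(Q_y)^2\le9^\ell\ell\tau'.$$
By Paley–Zygmund, $\|Q_y\|^2\ge1/2$ with probability at least $9^{-\ell}/4$. By Markov's inequality, some influence of $Q_y$ exceeds $\tau/2$ with probability at most $9^{-\ell}/8$. So each round produces a regular polynomial with probability at least $9^{-\ell}/8$. Stop at a regular polynomial or after $\lceil8\cdot9^\ell\ln(1/\varepsilon)\rceil$ rounds. $\square$
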